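\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\mt}{\mathfrak{t}}
\newcommand{\mh}{\mathfrak{h}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title[A Torelli theorem for filtered Chow groups]{A Torelli theorem for the O'Grady and Shen--Yin filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
O'Grady defined a filtration on the $0$-cycles of a projective $K3$ surface, and Shen and Yin defined its noncommutative counterpart on the $1$-cycles of a cubic fourfold. We describe all isomorphisms of abstract groups which respect these filtrations. Each one is an automorphism of the field $\BC$ followed by an isomorphism of transcendental Chow motives, and the latter preserves the intersection forms up to a rational scalar.

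In particular, the filtered Chow group of a very general cubic fourfold is not isomorphic to that of any $K3$ surface. The results are unconditional.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Two filtrations}
This paper asks how much of a $K3$ surface, commutative or not, is remembered by the filtration on its Chow group.

For a projective $K3$ surface $X$, O'Grady's filtration on $\CH_0(X)$ controls the second Chern classes of sheaves and complexes \cite{OG,V15,SYZ}. Shen and Yin proposed that every $K3$ category has a filtration of this kind, which governs the Beauville--Voisin filtrations of its moduli spaces \cite[Speculation 0.1]{SY}. For the Kuznetsov category of a nonsingular cubic fourfold $Y$, they constructed a candidate on $\CH_1(Y)$.

We treat the two cases together. Let $V$ be $X$ or $Y$, and put
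\[
A(X)=\CH_0(X)/\BZ[o_X],\qquad A(Y)=\CH_1(Y)/\BZ[l_0].
\]
Here $[o_X]$ is the Beauville--Voisin class \cite{BV}, and $l_0$ is a \emph{canonical} line: $3[l_0]$ is the cube of the hyperplane class. A line is \emph{special} if, as a point of the Fano variety $F$ of lines, it is rationally equivalent to a point of a uniruled divisor. Let $S_1(X)\subset A(X)$ be the set of classes of points, and let $S_1(Y)\subset A(Y)$ be the set of classes of special lines. The filtrations of O'Grady and of Shen and Yin are given by the sets
\[
S_i(V)=\{\xi_1+\dots+\xi_i : \xi_j\in S_1(V)\}.
\]
In both cases $S_1(V)$ is the image of a map $c:B\to A(V)$, where $B$ is a nonsingular projective surface: $X$ itself, or the base of a uniruled divisor on~$F$.

The group $A(V)$ alone carries no information, since it is always a $\BQ$-vector space of dimension the continuum. Nor does the filtered group determine $V$. Derived equivalent $K3$ surfaces have isomorphic filtered groups \cite{SYZ}, and so do a general cubic containing a plane and its associated $K3$ surface \cite[Example 1.5]{SY}.

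\subsection{The Torelli theorem}
Let $\mt(V)$ be the transcendental part of the rational Chow motive of $V$ \cite{KMP,BP}. We normalize it, by a Tate twist in the cubic case, so that $\CH_0(\mt(V))=A(V)$. Its other Chow groups vanish. Its cohomology $T(V)$ is the transcendental part of $H^2(X,\BQ)$ or of $H^4(Y,\BQ)(1)$. We equip $T(V)$ with the intersection form, whose sign we change in the cubic case.

An automorphism $\tau$ of the field $\BC$ gives a conjugate variety $V^\tau$ and a filtered isomorphism $\tau_*:A(V)\to A(V^\tau)$. Our main result says that this is the only way in which a filtered isomorphism can fail to be algebraic.

\begin{thm}\label{main}
Let each of $V$ and $V'$ be a projective $K3$ surface or a nonsingular cubic fourfold. Let
\[
\phi:A(V)\to A(V')
\]
be an isomorphism of abstract groups such that $\phi(S_1(V))=S_1(V')$. Then there are $\tau\in\Aut(\BC)$ and an isomorphism of Chow motives
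\[
\alpha:\mt(V^\tau)\xrightarrow{\ \sim\ }\mt(V')
\]
with the following properties.
\begin{enumerate}
\item[(a)] We have $\phi=\alpha_*\circ\tau_*$.
\item[(b)] There is an irreducible surface $\Gamma\subset B^\tau\times B'$, surjecting onto both factors, such that $\alpha_*c^\tau(x)=c'(y)$ for every $(x,y)\in\Gamma$.
\item[(c)] The isomorphism of Hodge structures $\alpha^*:T(V')\to T(V^\tau)$ is a similarity: it multiplies the intersection form by a positive rational number.
\end{enumerate}
\end{thm}

Conversely, a pair $(\tau,\alpha)$ satisfying (b) clearly defines a filtered isomorphism. So the theorem describes all of them.

\begin{cor}\label{cor}
\leavevmode
\begin{enumerate}
\item[(a)] The filtered group $A(V)$ determines $\dim T(V)$. In particular, it determines the Picard number of a $K3$ surface. If $Y$ has no nonzero primitive Hodge class in $H^4$, then its filtered group is not isomorphic to that of any $K3$ surface.
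\item[(b)] If $V$ is defined over $\BQ$ and $V'$ has an isomorphic filtered group, then $\mt(V)\simeq\mt(V')$.
\item[(c)] An automorphism of $\mt(V)$ which maps $S_1(V)$ onto itself acts on $T(V)$ as a similarity.
\end{enumerate}
\end{cor}

By (a), the noncommutativity of a very general Kuznetsov category is already visible in the Shen--Yin filtration. By (c), the filtration is an additional structure on the motive. For instance, if $f$ is a nonsymplectic automorphism of order $5$ of $X$, then $1+f_*$ is an automorphism of $\mt(X)$. It does not map $S_1(X)$ onto itself, because $|1+\zeta|^2$ is irrational for a primitive fifth root of unity $\zeta$.

In Theorem \ref{main} (c) the multiplier need not be a square. Indeed, a symplectic involution acts trivially on $\CH_0$ \cite{V12}, so its quotient map gives a filtered isomorphism with multiplier $2$.

\subsection{Earlier work and scope}
Previous results go from an equivalence of categories to an isomorphism of filtrations \cite{SYZ,CLZZ,LL} or of motives \cite{Huy,FV1,FV2}. Theorem \ref{main} starts from a map which is not assumed to be algebraic or continuous in any sense, and produces the algebraic cycle.

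The model for the statement is the reconstruction of a curve from its abstract Jacobian and the subset of points of the curve, studied by Bogomolov, Korotiaev, and Tschinkel \cite{BKT} and by Zilber \cite{Zil}; see \cite{KLOS} for divisors in higher dimension. In our setting $A(V)$ is not an algebraic group, and $c$ is far from injective. It is therefore a correspondence, and not the variety, that has to be recovered.

This paper proves neither the sheaf/cycle conjecture \cite[Conjecture 0.3]{SY} nor Voisin's conjecture on coisotropic subvarieties \cite[Conjecture 0.4]{V16}, and it uses neither. We also leave open whether every Hodge similarity comes from a filtered isomorphism.

\subsection{Idea of the proof}
The cycles on a general hyperplane section of $V\subset\BP^g$ form a subgroup of $A(V)$ contained in $S_g(V)$. The bound $g$ is exactly the one allowed by Mumford's theorem on $2$-forms. Because of this equality, the filtered group detects intersections of such subgroups up to countable ambiguity.

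This allows us to carry out ruler constructions in the dual projective space, and then to recognize the subgroups of cycles defined over algebraically closed subfields of $\BC$. A theorem of Evans and Hrushovski \cite{EH} produces $\tau$; we borrow this use of their theorem from Topaz's work on function fields \cite{Top}. Finally, a constant cycle curve on $B'$ removes the remaining ambiguity.

\subsection{Conventions}
Varieties are over $\BC$, and points are complex points. Motives are covariant. The letters $k,K,L$, with or without indices, denote algebraically closed subfields of $\BC$. If $x$ is a point of a variety defined over $L$, then $L\gen{x}$ is the algebraic closure of $L(x)$, and the \emph{$L$-locus} of $x$ is the smallest closed subvariety defined over $L$ which contains $x$. We call $x$ \emph{generic over $L$} if its locus is the whole variety. \emph{Independent} means algebraically independent. We often use that, for countable $L$, the group $\Aut(\BC/L)$ is transitive on the generic points of an irreducible $L$-variety.

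\section{Fields of definition and two-forms}

We fix $V$, and write $A=A(V)$ and $S_i=S_i(V)$.

\subsection{The surface $B$}\label{secB}
Let $M$ be $X$ or $F$, with symplectic form $\sigma$. Each point $x\in M$ has a class $[x]\in A$. For $V=X$ we take $B=X$, $c(x)=[x]$, and $\sigma_B=\sigma$.

For $V=Y$, let $D\subset F$ be an irreducible uniruled divisor. Choose a nonsingular projective surface $B$, a nonsingular projective threefold $\widetilde D$, and surjective morphisms
\[
p:\widetilde D\to D,\qquad q:\widetilde D\to B,
\]
such that $\widetilde D$ is birational to $B\times\BP^1$ over $B$. As $q_*$ is bijective on $\CH_0$, there is a homomorphism $c:\CH_0(B)\to A$ with $c(q(z))=[p(z)]$ for all $z\in\widetilde D$. We have $p^*\sigma=q^*\sigma_B$ for a $2$-form $\sigma_B$ on $B$. It is nonzero, since a threefold in $F$ is not isotropic.

In both cases $c(B)=S_1$, this set generates $A$, and $A$ is torsion-free. See \cite{Roi} for $X$ and \cite[Lemmas 1.1, 1.2 and Proposition 1.3]{SY} for $Y$.

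We regard $V$ as a subvariety of $\BP^g$. For $Y$ we have $g=5$. For $X$ we use any very ample complete linear system, so that $g\geq3$ is the genus of a hyperplane section.

\subsection{Fields of definition}
Let $k$ be any countable algebraically closed field over which all of this is defined. Other fields are assumed to contain $k$. The words ``generic'' and ``independent'' refer to $k$ unless another field is named.

The group $\Aut(\BC/k)$ acts on $A$, compatibly with $c$. Let $A_L\subset A$ be the subgroup generated by $c(B(L))$. It is countable if $L$ is.

\begin{lem}\label{fields}
Let $L$ be countable.
\begin{enumerate}
\item[(a)] Let $(\xi_z)_{z\in Z}$ be an algebraic family of classes in $A$, defined over $L$, with $Z$ irreducible. If $\xi_z\in A_L$ for one point $z$ generic over $L$, then the family is constant.
\item[(b)] If $L_1$ and $L_2$ are extensions of $L$, independent over $L$, then $A_{L_1}\cap A_{L_2}=A_L$.
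\item[(c)] An element of $A$ with countable orbit under $\Aut(\BC/L)$ lies in $A_L$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By conjugation, the family takes the same value at all points generic over $L$. The set where it takes this value is a countable union of closed subsets \cite[Section 3.1]{Vbook}. Hence it is all of $Z$.

(b) Suppose that $\sum m_ic(x_i)=\sum n_jc(y_j)$ with $x_i\in B(L_1)$ and $y_j\in B(L_2)$. The $L$-locus of $(x,y)$ is the product of the loci of $x$ and $y$. By (a), the equality persists when $y$ is replaced by an $L$-point of its locus.

(c) The element $\xi$ lies in $A_{L_1}$ for some countable $L_1\supset L$. Choose uncountably many $\gamma_i\in\Aut(\BC/L)$ such that the fields $\gamma_iL_1$ are pairwise independent over $L$. Two of the classes $\gamma_i\xi$ coincide, so they lie in $A_L$ by (b). Then so does $\xi$.
\end{proof}

\begin{lem}\label{move}
If $L$ has infinite transcendence degree over $k$, then every $x\in B(L)$ is rationally equivalent on $B$ to a combination of generic points lying in $B(L)$.
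\end{lem}

\begin{proof}
Choose a nonsingular connected curve $C\subset B$ through $x$ which is defined over $L$ but not over $k$. Both $C$ and $x$ are defined over some $L_0\subset L$ of finite transcendence degree over $k$. Write $x\sim D_1-D_2$ on $C$, where each $D_i$ is an $L$-point, generic over $L_0$, of a very ample linear system defined over $L_0$. No point of $D_i$ lies in $C(L_0)$. Hence none lies on a curve defined over $k$.
\end{proof}

\subsection{Mumford's invariant}
We use Mumford's theorem \cite{Mum} in the language of absolute differentials, as in \cite{GG}. Let $\Omega=\Omega^1_{\BC/k}$, and let $\Omega_L\subset\Omega$ be the $\BC$-span of the $dt$ with $t\in L$. The dimension of $\Omega_L$ is the transcendence degree of $L$ over $k$, and $dt\in\Omega_L$ if and only if $t\in L$. Two fields are independent if and only if the corresponding subspaces intersect trivially.

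A point $x\in M$ is a morphism from $\mathrm{Spec}\,\BC$ to the $k$-model of $M$, so it gives an element $x^*\sigma\in\wedge^2\Omega$.

\begin{lem}\label{mumford}
There is a homomorphism $\omega:A\to\wedge^2\Omega$ with $\omega([x])=x^*\sigma$ for all $x\in M$.
\end{lem}

\begin{proof}
Suppose that $\sum_{i=1}^r n_i[x_i]=0$ in $A$. By Lemma \ref{fields} (a), the same relation holds along the $k$-locus $Z\subset M^r$ of $(x_i)$. By Bloch and Srinivas \cite{BS}, \cite[Theorem 3.1]{Vbook}, a multiple of the corresponding family of cycles on $V$ is rationally equivalent to a constant family over a dense open subset of $Z$. So the $2$-form which this family induces from $H^{2,0}(X)$, or from $H^{3,1}(Y)$, is zero. That form is $\sum n_i\mathrm{pr}_i^*\sigma$, by \cite{BD} in the cubic case. Hence $\sum n_ix_i^*\sigma=0$.
\end{proof}

The \emph{support} of $\xi\in A$ is the smallest subspace $W\subset\Omega$ with $\omega(\xi)\in\wedge^2W$. Its dimension, which is even, is the \emph{rank} of $\xi$. For $x\in B$ we have $\omega(c(x))=x^*\sigma_B$. Thus the support of $c(x)$ is $\Omega_{k\gen{x}}$ if $x$ is generic, and is zero otherwise. The support of an element of $A_L$ lies in $\Omega_L$. In particular,
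\begin{equation}\label{genpt}
x\text{ generic and }c(x)\in A_L\quad\Longrightarrow\quad x\in B(L).
\end{equation}

Elements of $S_i$ have rank at most $2i$. We call $\xi$ \emph{regular} if it lies in $S_g$ and has rank $2g$. If we write a regular element as $c(x_1)+\dots+c(x_g)$, then its support is $\Omega_{k\gen{x_1,\dots,x_g}}$ for dimension reasons. Therefore
\begin{equation}\label{reg}
\xi\text{ regular with support in }\Omega_L\quad\Longrightarrow\quad\xi\in A_L.
\end{equation}

\begin{lem}\label{linalg}
Let $\xi$ have rank $2r$ and support $W$. If $\xi+m\eta$ has rank at most $2r$ for all $m\in\BZ$, then $\omega(\eta)\in W\wedge\Omega$.
\end{lem}

\begin{proof}
The polynomial $(\omega(\xi)+m\,\omega(\eta))^{r+1}$ in $m$ vanishes. Its linear term gives $\omega(\xi)^r\wedge\omega(\eta)=0$, and $\omega(\xi)^r$ spans $\wedge^{2r}W$.
\end{proof}

The kernel of $\omega$ is uncountable, so $\omega(\eta)$ does not in general bound the field of definition of $\eta$. The next statement gets around this by means of \eqref{reg}.

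\begin{prop}\label{count}
Let $\xi$ and $\xi'$ be regular elements whose supports $W$ and $W'$ intersect trivially. Then the set
\[
R(\xi,\xi')=\{\eta\in A:\ \xi+\BZ\eta\subset S_g\ \text{ and }\ \xi'+\BZ\eta\subset S_g\}
\]
is countable.
\end{prop}

\begin{proof}
We have $W+W'=\Omega_L$ for a countable field $L$. Let $\eta\in R(\xi,\xi')$. By Lemma \ref{linalg},
\[
\omega(\eta)\in(W\wedge\Omega)\cap(W'\wedge\Omega)=W\wedge W'.
\]
The polynomial $(\omega(\xi)+m\,\omega(\eta))^g$ is nonzero at $m=0$, so $\xi+m\eta$ is regular for some $m\neq0$. By \eqref{reg}, both $\xi$ and $\xi+m\eta$ lie in $A_L$. Thus a nonzero multiple of $\eta$ lies in the countable group $A_L$. As $A$ is torsion-free, there are only countably many such $\eta$.
\end{proof}

\section{Hyperplane sections}

Let $\BP$ be the projective space of hyperplanes in $\BP^g$. For $u\in\BP$, let $J_u\subset A$ be the subgroup of classes of cycles supported on the corresponding hyperplane section of $V$. This section contains all the special geometry that we need.

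\subsection{The incidence hypersurface}

\begin{prop}\label{geom}
There is an irreducible hypersurface $\CC\subset B\times\BP$ defined over $k$, with fibers $C_u\subset B$ and $\CC_x\subset\BP$, such that the following hold.
\begin{enumerate}
\item[(a)] We have $c(C_u)\subset J_u$ for all $u$, and $J_u\subset S_g$ for generic $u$.
\item[(b)] For generic $x$, the fiber $\CC_x$ is an irreducible hypersurface, and no irreducible curve $T\subset B$ through $x$ satisfies $T\times\CC_x\subset\CC$.
\item[(c)] For each generic line $\ell\subset\BP$, there is an element $\xi_\ell\in A_{k\gen{\ell}}$ of rank $2g-2$ which lies in $J_u$ for all $u\in\ell$.
\item[(d)] There is $u_0\in\BP$ such that $c$ vanishes on $C_{u_0}$.
\end{enumerate}
\end{prop}

Lines in $\BP$ depend on $2g-2$ parameters, so the support of $\xi_\ell$ is $\Omega_{k\gen{\ell}}$.

\begin{proof}[Proof for $K3$ surfaces]
Let $\CC$ be the universal hyperplane section. Then (b) is clear. By the theorem of Bogomolov and Mumford, some hyperplane section is a union of rational curves, which gives (d); see \cite{BV}. Every $C_u$ meets it, and so contains a point of class $[o_X]$. Since a divisor class of degree $g$ on a nonsingular $C_u$ is effective, (a) follows.

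The base points of a generic pencil $\ell$ span its axis $\BP^{g-2}$. Choose $g-1$ of them which span it. They are algebraic over $k(\ell)$ and they determine $\ell$, so they are independent generic points of $X$. The sum of their classes satisfies (c).
\end{proof}

\begin{proof}[Proof for cubic fourfolds]
For a line $l\subset Y$, let $l^\perp\simeq\BP^3\subset\BP$ be the set of hyperplanes containing it. Put
\[
\CC=\{(q(z),u): z\in\widetilde D,\ u\in p(z)^\perp\}.
\]
This is the image of a $\BP^3$-bundle over $\widetilde D$. For general $x$, the fiber $\CC_x$ is swept out by a nonconstant irreducible one-parameter family of $3$-planes. So $\CC_x$ and $\CC$ are irreducible hypersurfaces.

(a) The first assertion holds by construction. The second is the corollary at the end of \cite[Section 2.4]{SY}: a $1$-cycle supported on a general hyperplane section of $Y$ has its class in $S_5$.

(b) Suppose that $T$ exists. Then $\CC_{x'}=\CC_x$ for general $x'\in T$. Since $x$ is generic, the rulings over $T$ sweep out a surface $\Sigma\subset F$, and $l^\perp\subset\CC_x$ for all $l\in\Sigma$. A one-parameter family of these $3$-planes passes through a general point of $\CC_x$. They lie in the tangent hyperplane at that point and sweep out a fourfold. Hence $\CC_x$ is a hyperplane, which means that all lines of $\Sigma$ pass through one point of $Y$.

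Only finitely many points of $Y$ lie on a two-dimensional family of lines \cite[Corollary 2.2]{CS}. The lines through them form a closed subset of $F$ of dimension at most $2$, defined over $k$. It cannot contain the ruling over the generic point $x$, a contradiction.

(c) The axis of a generic pencil $\ell$ cuts out a nonsingular cubic surface. Take two skew lines $l_1,l_2$ on it. They are algebraic over $k(\ell)$ and they determine $\ell$, so they are independent generic points of $F$. Then $\xi_\ell=[l_1]+[l_2]$ has rank $8$. It lies in $A_{k\gen{\ell}}$ by Lemma \ref{fields} (c).

(d) It suffices to find a hyperplane section all of whose lines are canonical. On a general cubic, a five-nodal section has this property; see \cite[Lemma 3.2]{V08} and the proof of \cite[Lemma 1.8]{SY}. For arbitrary $Y$, take a limit $Y_0\subset Y$ of such sections in a one-parameter family of cubics.

The threefold $Y_0$ has finitely many singular points, each on at most a two-dimensional family of lines, and the lines in its smooth locus form a surface \cite{AK}. So the lines of $Y_0$ form a scheme of dimension at most $2$. On the other hand, the relative scheme of lines in the sections is the zero locus of a section of a rank $2$ bundle on a fivefold, so its components have dimension at least $3$. Hence each line of $Y_0$ is a limit of canonical lines, and is canonical.
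\end{proof}

\subsection{Three consequences}

\begin{lem}\label{twocurves}
Let $x\in B$ be generic, and let $(u,u')$ be a point of $\CC_x\times\CC_x$ which is generic over $k\gen{x}$. Then $x$ is algebraic over $k(u,u')$, and $u,u'$ are independent generic points of $\BP$.
\end{lem}

\begin{proof}
By Proposition \ref{geom} (b), $\CC$ dominates $\BP$. So $u$ and $u'$ are generic, and $C_u$ and $C_{u'}$ are curves. If $x$ were not algebraic over $k(u,u')$, its locus $T$ over $k\gen{u,u'}$ would be a common component of these curves. Then $T$ would be defined over $k\gen{x,u}\cap k\gen{x,u'}=k\gen{x}$. As $u$ is generic on $\CC_x$ over this field, we would get $T\times\CC_x\subset\CC$, which is excluded. The second assertion follows because $k(x,u,u')$ has transcendence degree $2+2(g-1)=2g$.
\end{proof}

\begin{lem}\label{big}
There is an effective, nef and big divisor on $B$ on whose support $c$ vanishes.
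\end{lem}

\begin{proof}
Let $u,u'$ be independent generic points of $\BP$. The curves $C_u$ and $C_{u'}$ meet, by Lemma \ref{twocurves} and conjugation. A common component $T$ would be defined over $k$, which would force $\CC=T\times\BP$. So there is none, and the class of $C_u$ is nef and big. Since $c\neq0$, we have $C_{u_0}\neq B$. Thus $C_{u_0}$ is a divisor in the same class.
\end{proof}

\begin{lem}\label{twolines}
Let $(\ell,\ell')$ be a generic pair of incident lines in $\BP$, meeting at $u$. Then $\xi_\ell+m\xi_{\ell'}$ is a regular element of $J_u$ for some $m\in\BZ$.
\end{lem}

\begin{proof}
All these elements lie in $J_u\subset S_g$. Let $W,W'$ be the supports of $\xi_\ell,\xi_{\ell'}$. Pairs of incident lines depend on $3g-2$ parameters, so
\[
\dim(W\cap W')=2(2g-2)-(3g-2)=g-2.
\]
If no $\xi_\ell+m\xi_{\ell'}$ were regular, Lemma \ref{linalg} would show that $\omega(\xi_{\ell'})$ maps to zero in $\wedge^2(W'/(W\cap W'))$. Then $\xi_{\ell'}$ would have rank at most $2(g-2)$, whereas its rank is $2g-2$.
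\end{proof}

\section{Recovering subfields}

\subsection{Closed subgroups}
Let $\mathcal G$ be the group of all automorphisms of the abstract group $A$ which map $S_1$ onto itself. It preserves each $S_i$, and $\Aut(\BC/k)$ acts through it. For $P\subset A$, let $\cl(P)$ be the set of elements which have a countable orbit under the pointwise stabilizer in $\mathcal G$ of some finite subset of $P$.

The set $\cl(P)$ is a subgroup containing $P$. We have $\cl(\cl(P))=\cl(P)$, because the stabilizer of finitely many elements with countable orbits has countable index. We call a subgroup $H$ \emph{closed} if $\cl(H)=H$. This notion depends only on the pair $(A,S_1)$. Each $A_L$ is closed, by Lemma \ref{fields} (c) applied to the countable subfields of $L$. We prove a converse.

\begin{thm}\label{closed}
Let $K$ be countable and of infinite transcendence degree over $k$, and let $H\supset A_K$ be a closed subgroup. There is an algebraically closed field $E\supset K$ such that, for generic $x\in B$,
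\[
c(x)\in H\quad\Longleftrightarrow\quad x\in B(E).
\]
\end{thm}

We fix $K$ and $H$ for the rest of this section. If $L$ has finite transcendence degree over $k$, then $K$ has an algebraically closed subfield which is of infinite transcendence degree over $k$ and independent of $L$. So every irreducible $k$-variety has $K$-points which are generic over $L$.

\subsection{Visible hyperplanes}
We call a generic point $u\in\BP$ \emph{visible} if $H\cap J_u$ contains a regular element. The line through two points $u,v$ is denoted by $u\vee v$.

\begin{lem}\label{visible}
\leavevmode
\begin{enumerate}
\item[(a)] Every generic point in $\BP(K)$ is visible.
\item[(b)] If $u,u'$ are visible and independent, then $J_u\cap J_{u'}\subset H$.
\item[(c)] Let $(\ell,\ell')$ be a generic pair of incident lines, each containing two independent visible points. Then $\ell\cap\ell'$ is visible.
\end{enumerate}
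\end{lem}

\begin{proof}
(a) Apply Lemma \ref{twolines} to two lines through the point which are defined over $K$ and form a generic incident pair. The regular element so obtained lies in $A_K$.(b) We first note the following, for generic $v,v'\in\BP$.
\begin{itemize}
\item[($*$)] If $H\cap J_v$ and $H\cap J_{v'}$ contain regular elements $\xi$ and $\xi'$ whose supports intersect trivially, then $J_v\cap J_{v'}\subset H$.
\end{itemize}
Indeed, $J_v\cap J_{v'}\subset R(\xi,\xi')$ by Proposition \ref{geom} (a). The latter set is preserved by the stabilizer of $\xi$ and $\xi'$ in $\mathcal G$, and it is countable by Proposition \ref{count}. So it lies in $\cl(H)=H$.

Now choose regular elements in $H\cap J_u$ and $H\cap J_{u'}$, and a field $L$ of finite transcendence degree over $k$ over which they and $u,u'$ are defined. Let $K_0\subset K$ be independent of $L$ and of infinite transcendence degree over $k$. Take independent generic points $a,b,a',b'\in\BP(K_0)$.

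By the proof of (a), the group $J_a$ contains a regular element of $A_{K_0}$. So ($*$) gives $J_u\cap J_a\subset H$, and thus $\xi_{u\vee a}\in H$. Likewise $\xi_{u\vee b}\in H$. By Lemma \ref{twolines}, $H\cap J_u$ contains a regular element with support in $\Omega_{k\gen{u,a,b}}$. In the same way, $H\cap J_{u'}$ contains one with support in $\Omega_{k\gen{u',a',b'}}$. These two spaces intersect trivially, and ($*$) applies.

(c) By (b), both $\xi_\ell$ and $\xi_{\ell'}$ lie in $H$. Now use Lemma \ref{twolines}.
\end{proof}

\subsection{Ruler constructions}
Write points of $\BP$ as $[w]$ with $w\in\BC^{g+1}$. Let $E=E(H)$ be the set of $t\in\BC$ such that $[e_0+te_1]$ is visible for some pair $(e_0,e_1)\in(K^{g+1})^2$ generic over $k\gen{t}$.

\begin{lem}\label{field}
If $t\in E$, then $[e_0+te_1]$ is visible for every such pair. Moreover, $E$ is a field containing $K$.
\end{lem}

\begin{proof}
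We use von Staudt's constructions. The general position required in Lemma \ref{visible} (c) is guaranteed by working in a generic frame.

Let $L$ have finite transcendence degree over $k$, and let $\mathbf e=(e_0,\dots,e_g)\in\mathrm{GL}_{g+1}(K)$ be generic over $L$. Consider the points of $\BP$ whose coordinates in this basis lie in $L$. The group $\mathrm{GL}_{g+1}$ is transitive on pairs of distinct points, and on pairs of distinct incident lines. Hence any two distinct such points are independent and generic, and any two distinct incident lines spanned by such points form a generic pair. So among these points, the visible ones are closed under intersecting two distinct incident joins. Those with coordinates in $k$ are visible by Lemma \ref{visible} (a).

For $t\in L$ and distinct indices $i,j,m$ we have, omitting brackets,
\begin{align*}
e_m+te_j&=\big((e_i+te_j)\vee(e_i-e_m)\big)\cap(e_m\vee e_j),\\
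e_i+te_m&=\big((e_i+te_j)\vee(e_j-e_m)\big)\cap(e_i\vee e_m).
\end{align*}
Thus the visibility of $[e_i+te_j]$ does not depend on $i\neq j$. Given two pairs as in the statement, choose a third pair $(e_2,e_3)$ over $K$ which is generic over the field generated by $t$ and by both of them. Since $g\geq3$, either of the given pairs can be completed, together with the third, to a basis over $K$ which is generic over $k\gen{t}$. This proves the first assertion.

For $s,t\in E$, take $L=k\gen{s,t}$. The identities
\begin{align*}
e_0-st\,e_2&=\big((e_0+se_1)\vee(e_1+te_2)\big)\cap(e_0\vee e_2),\\
e_0+se_1+te_2&=\big((e_0+se_1)\vee e_2\big)\cap\big((e_0+te_2)\vee e_1\big),\\
e_0+(s+t)e_1&=\big((e_0+se_1+te_2)\vee(e_1-e_2)\big)\cap(e_0\vee e_1)
\end{align*}
show that $-st\in E$ and $s+t\in E$. If $t\neq0$, then $[e_1+t^{-1}e_0]=[e_0+te_1]$, so $t^{-1}\in E$. Finally, $K\subset E$ by Lemma \ref{visible} (a).
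\end{proof}

In particular, $E(H)$ does not change if $K$ is replaced by an algebraically closed subfield of infinite transcendence degree over $k$.

\subsection{Coordinates on $B$}
Let $e=(e_0,e_1,e_2,e_3)\in(K^{g+1})^4$ be generic, and let $x\in B$ be generic over $k\gen{e}$. We say that $x$ has \emph{coordinates} $(a,b)\in\BC^2$ with respect to $e$ if
\[
u=[e_0+ae_1]\quad\text{and}\quad u'=[e_2+be_3]
\]
lie on $\CC_x$.

\begin{lem}\label{coord}
Every such $x$ has coordinates. For any choice $(a,b)$ of them, $k\gen{e,x}=k\gen{e,a,b}$, and
\[
c(x)\in H\quad\Longleftrightarrow\quad a,b\in E.
\]
Conversely, any $a,b\in\BC$ which are algebraically independent over $k\gen{e}$ are coordinates of such a point.
\end{lem}

\begin{proof}
The lines $\ell=e_0\vee e_1$ and $\ell'=e_2\vee e_3$ are independent and generic over $k\gen{x}$. So each meets $\CC_x$ in a nonempty finite set, not containing $[e_1]$ or $[e_3]$, and $(u,u')$ is generic on $\CC_x\times\CC_x$ over $k\gen{x}$. Lemma \ref{twocurves} gives the equality of fields. It follows that $a,b$ are algebraically independent over $k\gen{e}$, so that $e$ is generic over $k\gen{a,b}$. By Lemma \ref{field}, we have $a,b\in E$ if and only if $u$ and $u'$ are visible.

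Suppose that $c(x)\in H$. Then $\xi_\ell+c(x)$ lies in $H\cap J_u$, and it has rank $2g$ because $x$ and $\ell$ are independent. So $u$ is visible, and likewise $u'$. Conversely, if $u$ and $u'$ are visible, then $c(x)\in J_u\cap J_{u'}\subset H$ by Lemmas \ref{twocurves} and \ref{visible} (b). The last assertion follows by conjugation over $k\gen{e}$.
\end{proof}

\subsection{Extracting roots}
A ruler does not solve polynomial equations. We obtain their roots by reversing the construction of the coefficients from the roots, which is possible by a dimension count.

\begin{lem}\label{exchange}
Let $L$ be countable, let $x_1,\dots,x_r\in B$, and let $(y_1,\dots,y_r)\in B^r$ be generic over $L$. If all $c(y_j)$ lie in $\cl(A_L\cup\{c(x_i)\}_i)$, then all $c(x_i)$ lie in $\cl(A_L\cup\{c(y_j)\}_j)$.
\end{lem}

\begin{proof}
There is a finite set $P\subset A_L$ such that all $c(y_j)$ lie in $\cl(P\cup\{c(x_i)\}_i)$. Let $\psi\in\mathcal G$ fix $P$ and the $c(y_j)$ pointwise, and write $\psi c(x_i)=c(x_i')$. Then
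\[
c(y_j)\in\cl(P\cup\{c(x'_i)\}_i)\subset A_{L\gen{x'_1,\dots,x'_r}}.
\]
By \eqref{genpt}, we get $L\gen{y_1,\dots,y_r}\subset L\gen{x'_1,\dots,x'_r}$. The first field has transcendence degree $2r$ over $L$, so the two are equal. Hence $\psi c(x_i)$ lies in the countable group $A_{L\gen{y_1,\dots,y_r}}$, which does not depend on $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
We first show that $E$ is algebraically closed. Let $\theta_1,\dots,\theta_r$ be the roots of an irreducible polynomial over $E$. Choose $k\subset K_1\subset K$ such that both extensions have infinite transcendence degree. Choose $\lambda_0,\dots,\lambda_{r-1},s_1,\dots,s_r\in K$ algebraically independent over $K_1(\theta_1,\dots,\theta_r)$, and put
\[
t_i=\lambda_0+\lambda_1\theta_i+\dots+\lambda_{r-1}\theta_i^{r-1}.
\]
By the Vandermonde determinant, the $2r$ numbers $t_i,s_i$ are algebraically independent over $K_1$. Let $a_1,\dots,a_r$ be the elementary symmetric functions of the $t_i$. They lie in $E$, and the $a_i,s_i$ are again algebraically independent over $K_1$.

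Fix a generic $e$ defined over $K_1$. Take points $x_i$ with coordinates $(t_i,s_i)$ and points $y_i$ with coordinates $(a_i,s_i)$. By Lemma \ref{coord}, the tuple $(y_1,\dots,y_r)$ is generic over $K_1$, and $c(y_i)\in H$.

Apply Lemmas \ref{field} and \ref{coord} to $K_1$ and to the closed subgroup
\[
H_1=\cl(A_{K_1}\cup\{c(x_i)\}_i).
\]
The field $E(H_1)$ contains the $t_i$ and $s_i$, hence the $a_i$. Therefore $c(y_i)\in H_1$. Lemma \ref{exchange} now gives
\[
c(x_i)\in\cl(A_{K_1}\cup\{c(y_j)\}_j)\subset H,
\]
and so $t_i\in E$. But $t_1,\dots,t_r$ are distinct and conjugate over $E$. Thus $r=1$.

Finally, for generic $x\in B$, choose $e$ over $K$ generic over $k\gen{x}$. Since $E$ is algebraically closed, Lemma \ref{coord} says that $c(x)\in H$ if and only if $x\in B(E)$.
\end{proof}

\section{Proof of the Torelli theorem}

Let $\phi:A\to A'$ be as in Theorem \ref{main}. Objects attached to $V'$ carry a prime. Note that $\phi(S_i)=S_i'$ for all $i$, and that $\phi$ preserves closed subgroups.

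\subsection{The field automorphism}

\begin{lem}\label{base}
The countable fields of definition $k$ and $k'$ can be chosen so that, whenever $\phi c(x)=c'(y)$, the point $x$ is generic over $k$ if and only if $y$ is generic over $k'$. Moreover, there are countable extensions $K/k$ and $K'/k'$ of infinite transcendence degree with $\phi(A_K)=A'_{K'}$.
\end{lem}

\begin{proof}
Let $C\subset B$ be an irreducible curve of geometric genus $h$, and let $x_0\in C$. Take a countable field of definition $L'$ for the primed data with $\phi c(x_0)\in A'_{L'}$. If $y_1,\dots,y_N\in B'$ have classes in $\phi c(C)$, then Riemann--Roch on the normalization of $C$ gives
\[
c'(y_1)+\dots+c'(y_N)\in S'_h+A'_{L'}.
\]
The rank of this element, computed over $L'$, is at most $2h$. So at most $h$ such points are independent and generic over $L'$. Adjoining a maximal independent set of them to $L'$, we obtain a countable field over which no point with class in $\phi c(C)$ is generic.

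Now construct increasing sequences of countable fields $k_i$ and $k'_i$ such that $k'_{i+1}$ has this property for all curves defined over $k_i$, and symmetrically for $\phi^{-1}$. A point of a surface which is not generic lies on a curve defined over the base field. Hence the unions $k$ and $k'$ satisfy the first assertion.

For the second, start with any countable extensions $K_0$ and $K'_0$ of infinite transcendence degree. Enlarge them successively so that $\phi(A_{K_i})\subset A'_{K'_{i+1}}$ and $\phi^{-1}(A'_{K'_i})\subset A_{K_{i+1}}$, and take the unions.
\end{proof}

We shall apply the following result to the extension $\BC/K$.

\begin{thm}[Evans--Hrushovski \cite{EH}]\label{EH}
Let $L/K$ be an extension of algebraically closed fields of transcendence degree at least $5$. Every automorphism of the lattice of algebraically closed intermediate fields is induced by an automorphism of $L$ which maps $K$ onto itself.
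\end{thm}

The theorem is stated in \cite{EH} for the combinatorial geometry of $L/K$, whose lattice of closed sets is the lattice above.

\begin{prop}\label{tau}
There is $\tau\in\Aut(\BC)$ with $\tau K=K'$ such that $\phi(A_L)=A'_{\tau L}$ for all algebraically closed $L\supset K$.
\end{prop}

\begin{proof}
The group $A_L$ is closed, and by Lemma \ref{move} it is generated by classes of generic points. By Lemma \ref{base}, the group $\phi(A_L)$ has the same two properties and contains $A'_{K'}$. Theorem \ref{closed} and Lemma \ref{move} give $\phi(A_L)=A'_{L'}$ for some $L'\supset K'$. The same holds for $\phi^{-1}$.

Next, if $L_1,L_2\supset K$ and $A_{L_1}\subset A_{L_2}$, then $L_1\subset L_2$. Indeed, let $t\in L_1\setminus K$. Take a generic $e$ over $K$, an element $s\in K\setminus k\gen{e}$, and a point $x$ with coordinates $(t,s)$. Then $x\in B(L_1)$, so $x\in B(L_2)$ by \eqref{genpt}, and thus $t\in L_2$.

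It follows that $L\mapsto L'$ is an isomorphism between the lattices of algebraically closed intermediate fields of $\BC/K$ and $\BC/K'$. The fields $K$ and $K'$ are countable of infinite transcendence degree over $\BQ$, so some automorphism of $\BC$ maps $K'$ onto $K$. After composing with it, we may apply Theorem \ref{EH}.
\end{proof}

\subsection{The correspondence}
Replacing $V$ by $V^\tau$ and $\phi$ by $\phi\circ\tau_*^{-1}$, we arrive at the situation of the next proposition.

\begin{prop}\label{corr}
Suppose that the data attached to $V$ and $V'$ are defined over a countable field $K$. Let $\phi:A\to A'$ be an isomorphism with $\phi(S_1)=S'_1$ and $\phi(A_L)=A'_L$ for all algebraically closed $L\supset K$. Then there is an irreducible surface $\Gamma\subset B\times B'$, surjecting onto both factors, such that
\[
\phi c(x)=c'(y)\quad\text{for all }(x,y)\in\Gamma.
\]
If $d$ is its degree over $B$, then $d\,\phi\circ c=c'\circ\Gamma_*$ on $\CH_0(B)$.
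\end{prop}

\begin{proof}
In this proof $K$ is the base field for both varieties. If $x$ is generic and $\phi c(x)=c'(y)$, then $c(x)\in A_{K\gen{y}}$. By \eqref{genpt}, we conclude that
\begin{equation}\label{same}
y\text{ is generic and }K\gen{y}=K\gen{x}.
\end{equation}

For $\gamma\in\Aut(\BC/K)$, the map $\gamma^{-1}\phi\gamma$ satisfies the same hypotheses as $\phi$. We shall show that the homomorphism
\[
\epsilon_\gamma=\gamma^{-1}\phi\gamma-\phi
\]
vanishes on classes of generic points. It maps $A_L$ into $A'_L$. Its restriction to $A_L$ depends only on $\gamma|_L$, and is zero if $\gamma|_L$ is the identity.

\medskip
\noindent\emph{Step 1. Let $C\subset B$ be a nonsingular connected curve defined over a countable field $L\supset K$, and let $\gamma\in\Aut(\BC/L)$. Then $\epsilon_\gamma c(C)\subset A'_L$.}

This is a version of the stabilizer argument from the model theory of groups. Let $j:\mathrm{Jac}(C)\to A$ be the homomorphism induced by $c$. Since $C$ has an $L$-point, it suffices to show that $\epsilon_\gamma j(a)\in A'_L$ for each $a\in\mathrm{Jac}(C)$. Note that $j(a)\in A_{L\gen{a}}$.

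Choose $b\in\mathrm{Jac}(C)$ generic over $L\gen{a,\gamma a}$. The field $L\gen{b}$ is linearly disjoint over $L$ from both $L\gen{a}$ and $L\gen{\gamma a}$. So there is $\gamma_1\in\Aut(\BC/L)$ which agrees with $\gamma$ on $L\gen{a}$ and is the identity on $L\gen{b}$. Then
\[
\epsilon_\gamma j(a)=\epsilon_{\gamma_1}j(a+b)\in A'_{L\gen{a}}\cap A'_{L\gen{a+b}}.
\]
As $a$ and $a+b$ are independent over $L$, this intersection is $A'_L$ by Lemma \ref{fields} (b).

\medskip
\noindent\emph{Step 2. If $x$ and $\gamma x$ are independent generic points of $B$, then $\epsilon_\gamma c(x)=0$.}

Fix a very ample linear system on $B$ defined over $K$. Among its members through $x$ and $\gamma x$, take one, $C$, which is generic over $K\gen{x,\gamma x}$. Then $C$ is a generic member of the whole system, and both $x$ and $\gamma x$ are generic on $C$ over $L=K\gen{C}$.

Every finite extension of $K(x)$ in $\BC$ has the form $K(z)$, where $z$ is a generic point of a nonsingular projective $K$-surface $Z$ with a morphism $\pi:Z\to B$ such that $\pi(z)=x$. By Bertini's theorem, $\pi^{-1}(C)$ is irreducible. Both $z$ and $\gamma z$ are generic on this curve over $L$, so $z\mapsto\gamma z$ defines an $L$-isomorphism $L(z)\to L(\gamma z)$. Passing to the union over all $z$, we see that $\gamma|_{K\gen{x}}$ extends to an element of $\Aut(\BC/L)$. By Step 1,
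\[
\eta:=\epsilon_\gamma c(x)\in A'_L.
\]

Applying \eqref{same} to $\gamma^{-1}\phi\gamma$ and to $\phi$, we write $\eta=c'(y_1)-c'(y_2)$ with generic points $y_1,y_2\in B'(K\gen{x})$. We may choose $Z$ so that $y_i=\pi_i(z)$ for generically finite $K$-morphisms $\pi_i:Z\to B'$. Consider the family
\[
\eta_w=c'(\pi_1(w))-c'(\pi_2(w)),\qquad w\in Z.
\]
By Lemma \ref{fields} (a), it is constant on $\pi^{-1}(C)$, with value $\eta$. By conjugation, it is constant on $\pi^{-1}(C_1)$ for every generic member $C_1$ of the linear system. Each of these curves meets $\pi^{-1}(C)$, and they cover all generic points of $Z$. So $\eta_w=\eta$ at a point $w$ generic over $L$, and hence on all of $Z$.

Let $C_0\subset B'$ be the divisor of Lemma \ref{big}. The divisors $\pi_1^*C_0$ and $\pi_2^*C_0$ are nef and big, so their supports meet by the Hodge index theorem. At a common point $w$ we have $\eta_w=0$. Thus $\eta=0$.

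\medskip
\noindent\emph{Step 3. Conclusion.}

Let $x$ be generic and let $\gamma\in\Aut(\BC/K)$ be arbitrary. Write $\gamma=\gamma_2\gamma_1$ with $\gamma_1x$ generic over $K\gen{x,\gamma x}$. Applying Step 2 twice, we get
\[
\phi c(\gamma x)=\gamma_2\phi c(\gamma_1x)=\gamma\phi c(x).
\]
Choose $y$ with $\phi c(x)=c'(y)$, and let $\Gamma$ be the $K$-locus of $(x,y)$. By \eqref{same}, it is a surface surjecting onto both factors. Its generic points are the pairs $(\gamma x,\gamma y)$, and they all satisfy the required relation.

The $d$ points of $\Gamma$ over a generic point of $B$ are generic on $\Gamma$. So $d\,\phi\circ c=c'\circ\Gamma_*$ holds on generic points of $B$, and therefore on $\CH_0(B)$ by Lemma \ref{move}. The algebraic family $c'(\Gamma_*x)-d\,c'(y)$, with $(x,y)\in\Gamma$, vanishes at generic points and hence everywhere. As $A'$ is torsion-free, $\phi c(x)=c'(y)$ on all of $\Gamma$.
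\end{proof}

\subsection{Motives and intersection forms}
We use Vial's criterion \cite[Theorem 3.18]{Via}: a morphism of complex Chow motives which is surjective on all rational Chow groups has a right inverse. Applying it also to the morphism from $0$ to the kernel, we see that a morphism which is bijective on all Chow groups is an isomorphism.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{tau}, we may assume that $\tau=\mathrm{id}$ and that Proposition \ref{corr} applies. The map $c$ is induced by a morphism of motives $c:\mh(B)\to\mt(V)$. It is surjective on Chow groups, so it has a right inverse $s$. Put
\[
\alpha=\tfrac1d\,c'\circ\Gamma\circ s:\mt(V)\to\mt(V').
\]
Then $\alpha_*=\phi$, so $\alpha$ is an isomorphism. This proves (a) and (b).

For (c), we first observe that $c^*:T(V)\to H^2(B,\BQ)$ multiplies the intersection form by a positive rational number. This is clear for a $K3$ surface. For a cubic, identify $T(Y)$ with the transcendental part of $H^2(F,\BQ)$, with its Beauville--Bogomolov form $q_F$ \cite{BD}. In the notation of Section \ref{secB}, we have $p^*t=q^*c^*t$ for all $t\in T(Y)$, since this holds for $\sigma$ and the Hodge structure $T(Y)$ is irreducible. Let $h$ be an ample class on $F$, and let $m>0$ be the degree of $p^*h$ on a general fiber of $q$. Fujiki's relation gives
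\[
m\int_B(c^*t)^2=\deg(p)\int_F t^2\cdot h\cdot D=\deg(p)\,q_F(h,D)\,q_F(t),
\]
and $q_F(h,D)>0$. This proves the observation.

Let $\widetilde\Gamma$ be a resolution of $\Gamma$, with projections $\pi$ to $B$ and $\pi'$ to $B'$. By (b), the two morphisms
\[
\alpha\circ c\circ\pi,\ \ c'\circ\pi':\ \mh(\widetilde\Gamma)\to\mt(V')
\]
agree on $\CH_0$. As in the proof of Lemma \ref{mumford}, they induce the same $2$-form on $\widetilde\Gamma$. Since $T(V')$ is irreducible, it follows that
\[
\pi^*c^*\alpha^*=\pi'^*c'^*\quad\text{on }T(V').
\]
Each of $\pi^*$, $\pi'^*$, $c^*$, $c'^*$ multiplies the intersection form by a positive rational number. Hence so does $\alpha^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The motive $\mt(V^\tau)$ is the conjugate of $\mt(V)$, so $\dim T(V^\tau)=\dim T(V)$. This dimension is $22-\rho(X)\leq21$ for a projective $K3$ surface, and it is $22$ for a cubic with no nonzero primitive Hodge class.

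(b) In this case $V^\tau\simeq V$ for every $\tau$.

(c) The automorphism $\alpha$ and its inverse are defined over a countable field $K$, so they commute with $\Aut(\BC/K)$ on $A$. By Lemma \ref{fields} (c), they preserve $A_L$ for all $L\supset K$. Thus Proposition \ref{corr} applies to $\alpha_*$, and the argument for Theorem \ref{main} (c) applies to $\alpha$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A. Altman, S. Kleiman, {\em Foundations of the theory of Fano schemes.} Compos. Math. 34 (1977), 3--47.

\bibitem{BD} A. Beauville, R. Donagi, {\em La vari\'et\'e des droites d'une hypersurface cubique de dimension $4$.} C. R. Acad. Sci. Paris S\'er. I Math. 301 (1985), 703--706.

\bibitem{BV} A. Beauville, C. Voisin, {\em On the Chow ring of a $K3$ surface.} J. Algebraic Geom. 13 (2004), 417--426.

\bibitem{BS} S. Bloch, V. Srinivas, {\em Remarks on correspondences and algebraic cycles.} Amer. J. Math. 105 (1983), 1235--1253.

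\bibitem{BKT} F. Bogomolov, M. Korotiaev, Yu. Tschinkel, {\em A Torelli theorem for curves over finite fields.} Pure Appl. Math. Q. 6 (2010), 245--294.

\bibitem{BP} M. Bolognesi, C. Pedrini, {\em The transcendental motive of a cubic fourfold.} J. Pure Appl. Algebra 224 (2020), 106333.

\bibitem{CLZZ} Z. Chen, Z. Li, R. Zhang, X. Zhang, {\em Filtrations on the derived category of twisted $K3$ surfaces.} arXiv:2402.13793.

\bibitem{CS} I. Coskun, J. Starr, {\em Rational curves on smooth cubic hypersurfaces.} Int. Math. Res. Not. IMRN (2009), no. 24, 4626--4641.

\bibitem{EH} D. M. Evans, E. Hrushovski, {\em The automorphism group of the combinatorial geometry of an algebraically closed field.} J. London Math. Soc. (2) 52 (1995), 209--225.

\bibitem{FV1} L. Fu, C. Vial, {\em A motivic global Torelli theorem for isogenous $K3$ surfaces.} Adv. Math. 383 (2021), 107674.

\bibitem{FV2} L. Fu, C. Vial, {\em Cubic fourfolds, Kuznetsov components, and Chow motives.} Doc. Math. 28 (2023), 827--856.

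\bibitem{GG} M. Green, P. Griffiths, {\em On the tangent space to the space of algebraic cycles on a smooth algebraic variety.} Ann. of Math. Stud. 157, Princeton Univ. Press, 2005.

\bibitem{Huy} D. Huybrechts, {\em Motives of isogenous $K3$ surfaces.} Comment. Math. Helv. 94 (2019), 445--458.

\bibitem{KMP} B. Kahn, J. Murre, C. Pedrini, {\em On the transcendental part of the motive of a surface.} Algebraic cycles and motives, Vol. 2, 143--202, Cambridge Univ. Press, 2007.

\bibitem{KLOS} J. Koll\'ar, M. Lieblich, M. Olsson, W. Sawin, {\em What determines an algebraic variety?} Ann. of Math. Stud. 216, Princeton Univ. Press, 2023.

\bibitem{LL} S. Li, Z. Li, {\em Twisted Beauville--Voisin class is Beauville--Voisin.} arXiv:2612.26214.

\bibitem{Mum} D. Mumford, {\em Rational equivalence of $0$-cycles on surfaces.} J. Math. Kyoto Univ. 9 (1968), 195--204.

\bibitem{OG} K. G. O'Grady, {\em Moduli of sheaves and the Chow group of $K3$ surfaces.} J. Math. Pures Appl. (9) 100 (2013), 701--718.

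\bibitem{Roi} A. A. Rojtman, {\em The torsion of the group of $0$-cycles modulo rational equivalence.} Ann. of Math. (2) 111 (1980), 553--569.

\bibitem{SY} J. Shen, Q. Yin, {\em $K3$ categories, one-cycles on cubic fourfolds, and the Beauville--Voisin filtration.} J. Inst. Math. Jussieu 19 (2020), 1601--1627. Our numbering follows the preprint version.

\bibitem{SYZ} J. Shen, Q. Yin, X. Zhao, {\em Derived categories of $K3$ surfaces, O'Grady's filtration, and zero-cycles on holomorphic symplectic varieties.} Compos. Math. 156 (2020), 179--197.

\bibitem{Top} A. Topaz, {\em Reconstructing function fields from rational quotients of mod-$\ell$ Milnor $K$-theory.} Math. Ann. 366 (2016), 337--385.

\bibitem{Via} C. Vial, {\em Remarks on motives of abelian type.} Tohoku Math. J. (2) 69 (2017), 195--220.

\bibitem{V08} C. Voisin, {\em On the Chow ring of certain algebraic hyper-K\"ahler manifolds.} Pure Appl. Math. Q. 4 (2008), 613--649.

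\bibitem{V12} C. Voisin, {\em Symplectic involutions of $K3$ surfaces act trivially on $\CH_0$.} Doc. Math. 17 (2012), 851--860.

\bibitem{Vbook} C. Voisin, {\em Chow rings, decomposition of the diagonal, and the topology of families.} Ann. of Math. Stud. 187, Princeton Univ. Press, 2014.

\bibitem{V15} C. Voisin, {\em Rational equivalence of $0$-cycles on $K3$ surfaces and conjectures of Huybrechts and O'Grady.} Recent advances in algebraic geometry, 422--436, Cambridge Univ. Press, 2015.

\bibitem{V16} C. Voisin, {\em Remarks and questions on coisotropic subvarieties and $0$-cycles of hyper-K\"ahler varieties.} $K3$ surfaces and their moduli, 365--399, Progr. Math. 315, Birkh\"auser, 2016.

\bibitem{Zil} B. Zilber, {\em A curve and its abstract Jacobian.} Int. Math. Res. Not. IMRN (2014), no. 5, 1425--1439.

\end{thebibliography}
\end{document}
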